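\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\allowdisplaybreaks

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\jap}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\artanh}{artanh}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remarks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Energy-supercritical Hartree equations]{Energy-supercritical Hartree equations:\\ scattering without a priori bounds}
\author{Claude}
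\date{Autonomous unpublished manuscript}

\begin{abstract}
The defocusing Hartree equation with kernel $|x|^{-\gamma}$ is energy-supercritical when $\gamma>4$. For $\gamma\geq3$ and $d\geq 2\gamma^2$, we prove that all spherically symmetric data in the critical Sobolev space, of any size, lead to global solutions that scatter. No bound on the solution is assumed; it is supplied by a new coercive monotonicity formula with critical scaling.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the defocusing nonlinear Schr\"odinger equation of Hartree type on $\R^d$,
\begin{equation}\label{hartree}
\begin{cases}
\ iu_t=-\Delta u+F(u),\qquad F(u)=\bigl(|x|^{-\gamma}*|u|^2\bigr)u,\\
\ u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $2<\gamma<d$. If $u$ is a solution, so is $\lambda^{(d+2-\gamma)/2}u(\lambda^2t,\lambda x)$. This rescaling preserves the $\dot H^{s_c}_x$ norm of the data, where
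$$
s_c:=\tfrac\gamma2-1 .
$$
The flow conserves the mass $\int|u|^2\,dx$ and the energy
$$
\frac12\int|\nabla u(x)|^2\,dx+\frac14\iint\frac{|u(x)|^2|u(a)|^2}{|x-a|^\gamma}\,dx\,da .
$$
For $\gamma>4$ we have $s_c>1$ and the equation is \emph{energy-supercritical}: a solution concentrating at the rate dictated by scaling would use up less and less of either conserved quantity.

Let $Z$ denote the Lorentz space $L^{\frac{2d}{d-\gamma},2}(\R^d)$.

\begin{definition}[Solution]
Let $I\ni0$ be an interval. We call $u:I\times\R^d\to\C$ a \emph{solution} to \eqref{hartree} if $u\in C_t\dot H^{s_c}_x\cap L^2_tZ$ on compact subintervals of $I$ and
$$
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-t')\Delta}F(u(t'))\,dt'\qquad\text{for }t\in I.
$$
Its \emph{scattering size} is $S_I(u):=\|u\|_{L^2_t(I;Z)}$. The solution is \emph{global} if $I=\R$. It \emph{scatters} if, in addition, $e^{-it\Delta}u(t)$ has limits in $\dot H^{s_c}_x$ as $t\to\pm\infty$.
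\end{definition}

The basic question is whether large data lead to global solutions that scatter. At the energy-critical exponent the answer is yes. For the power nonlinearity in three dimensions this is due to Bourgain \cite{Bourgain} (radial data) and Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}. For \eqref{hartree} with $\gamma=4$ it is due to Miao, Xu, and Zhao \cite{MXZ1,MXZ2}.

Above this exponent, the general results have been conditional. Following work of Kenig and Merle \cite{KM} on the wave equation, Killip and Visan \cite{KV} proved, for a range of supercritical powers in dimensions $d\geq5$, that a solution scatters \emph{provided} its critical Sobolev norm stays bounded. They point out that this hypothesis stands in for a conservation or monotonicity law at the critical regularity, which is missing, and that their arguments extend to Hartree equations. See \cite{MMZ,Murphy} for lower dimensions and \cite{Zheng} for a conditional theorem for \eqref{hartree}.

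For the power nonlinearity the hypothesis cannot be dropped. Merle, Rapha\"el, Rodnianski, and Szeftel \cite{MRRS} constructed smooth radial solutions that blow up in finite time, and Buck, Carballeira, G\'omez-Serrano, and Shi \cite{BCGS} have recently done so in dimensions three and four. See also \cite{Tao:system} for systems and \cite{SWZ} for the wave equation. Unconditional global results are available for equations that are supercritical by a logarithm \cite{Tao:log}, for specially prepared large data \cite{BDSW,KS}, for radial data outside a ball, where concentration at a point is impossible \cite{DAncona}, and for the quasilinear equivariant Skyrme model \cite{Li}.

We will show that for \eqref{hartree} in high dimensions, with rotational symmetry, the missing law exists. Symmetry is needed only in sufficiently many of the variables. Fix an integer $k\leq d$ and write $x=(x',x'')\in\R^k\times\R^{d-k}$. We call a function \emph{symmetric} if it depends only on $|x'|$ and $x''$. The case $k=d$ is spherical symmetry.

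\begin{theorem}[Spacetime bounds]\label{T:main}
Let $\gamma\geq3$ and $d\geq k\geq2\gamma^2$. Let $u_0\in\dot H^{s_c}_x(\R^d)$ be symmetric and put $A:=\|u_0\|_{\dot H^{s_c}_x}$. Then \eqref{hartree} has a unique global solution $u$, this solution scatters, and
\begin{gather}
\int_\R\int_{\R^d}\frac{|u(t,x)|^2}{|x'|^\gamma}\,dx\,dt\lesssim A^2,\label{main 1}\\
\|u\|_{L^\infty_t\dot H^{s_c}_x}\lesssim A(1+A)^{\gamma-2},\qquad S_\R(u)\lesssim A(1+A)^\gamma.\label{main 2}
\end{gather}
The implicit constants depend only on $d$, $k$, and $\gamma$.
\end{theorem}

\begin{corollary}[Regularity and stability]\label{C:main}
In the setting of Theorem~\ref{T:main}, if also $u_0\in\dot H^\sigma_x$ for some $\sigma\geq0$, then $u$ is bounded and scatters in $\dot H^\sigma_x$. In particular, symmetric Schwartz data yield global smooth solutions. Moreover, all data in some $\dot H^{s_c}_x$-neighbourhood of $u_0$, symmetric or not, lead to global solutions that scatter.
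\end{corollary}

To our knowledge, this is the first global regularity theorem for arbitrary radial data for a scale-invariant energy-supercritical Schr\"odinger equation on $\R^d$. The critical regularity may be as large as one likes, and the condition on the dimension does not involve the size of the data.

Theorem~\ref{T:main} rests on a statement about the \emph{linear} equation, in which the constants do not depend on the potential. For $\rho\geq0$ we write
$$
[\rho]:=\int_{\R^d}|x'|^{-\gamma}\rho(x)\,dx .
$$

\begin{theorem}[A critical monotonicity formula]\label{T:mono}
Let $\gamma$, $k$, $d$ be as in Theorem~\ref{T:main}. There are $c_0>0$ and a quadratic form $Q$ on symmetric functions, with
\begin{equation}\label{Q bounds}
\bigl\||x'|^{-s_c}f\bigr\|_2^2\lesssim Q(f)\lesssim\|f\|_{\dot H^{s_c}_x}^2,
\end{equation}
for which the following holds. Let $\rho:I\times\R^d\to[0,\infty)$ be measurable and symmetric, with $[\rho(t)]$ locally integrable on $I$. Then every symmetric solution $u\in C_t\dot H^{s_c}_x$ to
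\begin{equation}\label{linear}
iu_t=-\Delta u+Vu,\qquad V=|x|^{-\gamma}*\rho,
\end{equation}
obeys
\begin{equation}\label{mono}
Q(u(t_2))+c_0\int_{t_1}^{t_2}\int_{\R^d}\frac{|u(t,x)|^2}{|x'|^\gamma}\,dx\,dt\leq Q(u(t_1))
\end{equation}
for all $t_1<t_2$ in $I$.
\end{theorem}

The form $Q$ is given explicitly in \eqref{Q def} and is invariant under the scaling of \eqref{hartree}. For $V=0$, the resulting spacetime bound is a smoothing estimate of Kato--Yajima type \cite{KY}. The content of the theorem is that it survives an arbitrarily large, time-dependent Riesz potential.

\begin{remarks}
1. The hypothesis $k\geq2\gamma^2$ is used only to verify \eqref{conditions} below. These conditions also hold, for instance, when $(k,\gamma)=(26,4.1)$ or $(28,4.5)$.

2. We do not treat general non-symmetric data, low dimensions, or the Coulomb kernel $\gamma=d-2$. Some restriction on $\gamma$ is to be expected: after normalizing the kernel, the formal limit $\gamma\to d$ is the cubic NLS, which has radial blowup solutions for $d=8,9$ by \cite{MRRS}.
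\end{remarks}

\subsection{Outline of the proof}
Suppose for simplicity that $k=d$. The potential generated by a radial density is radial and superharmonic, so its force points away from the origin. A classical particle in such a field may gain a great deal of energy, but it gains none while it is moving inward. Its distance of closest approach is therefore bounded below in terms of its initial speed and its angular momentum, however strong the field is. For radial wave functions, the Hardy constant $\frac{d-2}2$ plays the part of the angular momentum. This suggests measuring the critical norm of the \emph{incoming} part of the solution only. We take
$$
Q(f)=\bigl\langle\beta(D)|x|^{-s_c}f,\,|x|^{-s_c}f\bigr\rangle,
$$
where $D$ is the generator of dilations, and $\beta(\mu)$ is positive, decreasing, and comparable to $|\mu|^{2s_c}$ as $\mu\to-\infty$.

The contribution of the Laplacian to $\frac d{dt}Q$ can be computed exactly; this is done in Section~\ref{S:mono}. The difficulty lies in the contribution of the potential. As there is no a priori control on the size of $V$, we cannot afford any error term: the commutator of $\beta(D)$ and $V$ must have a sign exactly. The direction of the force is not enough for this; see Remark~\ref{R:Fresnel}. In Section~\ref{S:potential} we show that, in the variable $\log|x|$, the force also dominates its own derivatives pointwise, with constants independent of the dimension. In Section~\ref{S:comm} we deduce that the commutator has a sign when $\beta$ varies on a scale $L\sim\gamma^2$. The Laplacian tolerates such a slowly varying $\beta$ once $d$ is slightly larger than $L$.

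In Section~\ref{S:global} we apply Theorem~\ref{T:mono} with $\rho=|u|^2$. The spacetime integral in \eqref{mono} then controls $V$ in $L^1_t$ as a multiplier on $\dot H^{s_c}_x$, and Theorem~\ref{T:main} follows. No compactness argument is needed.

Several ingredients have a long history. Positive commutators for repulsive potentials go back to Lavine \cite{Lavine}, and the description of incoming and outgoing waves by the Mellin transform to Perry \cite{Perry}. Exactly positive commutators of a function of position with a function of momentum were studied by Howland \cite{Howland} and Kato \cite{Kato}; we understand that Frank and Ivanisvili have recently found examples outside Kato's class. The closest antecedent of $Q$ is Soffer's monotone observable $\tanh(D/R)$, used in \cite{Soffer} for repulsive dilation-analytic potentials. The new features here are that the observable has the homogeneity of an arbitrarily high Sobolev norm, and that the potential has only finite smoothness, as a self-generated potential must be allowed to have.

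\section{Notation and useful lemmas}\label{S:notation}

\subsection{Some notation}
From now on $s:=s_c$; thus $2s=\gamma-2\geq1$. Implicit constants depend only on $d$, $k$, $\gamma$, and any Sobolev exponent in play. We write $\jap\mu=(1+\mu^2)^{1/2}$. Inner products are linear in the first slot and Fourier transforms are unitary. Derivatives in $x'$ and $x''$ are written $\nabla',\Delta'$ and $\nabla'',\Delta''$. When $k=d$, everything involving $x''$ is to be omitted.

We fix the parameters
$$
n:=\bigl\lceil\gamma-\tfrac32\bigr\rceil,\qquad L:=\tfrac\gamma2+n\bigl(\tfrac{3\gamma}2+1\bigr),\qquad c:=\tfrac12\sqrt{L^2+1},\qquad\nu:=\tfrac{k-2}2 .
$$
Note that $n\geq2s+\frac12$. All that we need from the dimension is
\begin{equation}\label{conditions}
\nu^2-s^2>c^2\qquad\text{and}\qquad k>\gamma+4n+2 .
\end{equation}
Let us check this when $k\geq2\gamma^2$. As $n<\gamma-\frac12$, we have $\gamma+4n+2<5\gamma<k$ and $L<\frac32\gamma^2+\frac34\gamma-\frac12$. Hence $k-2-L>\frac12\gamma^2-\frac34\gamma-\frac32\geq\frac34$, and so
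$$
(k-2)^2-L^2>\tfrac34k>1+(\gamma-2)^2,
$$
which is the first inequality in \eqref{conditions}.

We also put $m:=\lceil s\rceil+2$. By \eqref{conditions}, $m<k/2$ and $\max\{m,2s\}\leq k-2-\gamma$.

Let $\cD$ be the space of symmetric functions in $C_c^\infty(\{x'\neq0\})$. Hardy's inequality
\begin{equation}\label{Hardy}
\bigl\||x'|^{-\sigma}f\bigr\|_2\lesssim\bigl\||\nabla'|^\sigma f\bigr\|_2,\qquad0\leq\sigma<k/2,
\end{equation}
shows, by cutting off near $x'=0$, that $\cD$ is dense among the symmetric functions in $H^m_x$, and hence among those in $\dot H^s_x$.

\subsection{Strichartz estimates}
\begin{lemma}[Strichartz]\label{L:Strichartz}
If $iu_t+\Delta u=G$ on an interval $I\ni t_0$, then
$$
\|u\|_{L^\infty_t\dot H^s_x}+\|u\|_{L^2_tZ}\lesssim\|u(t_0)\|_{\dot H^s_x}+\|G\|_{L^1_t\dot H^s_x}.
$$
\end{lemma}

\begin{proof}
Apply the endpoint estimate of Keel and Tao \cite{KT} to each Littlewood--Paley piece of a free wave and square-sum. Then use the embedding $\dot B^s_{2d/(d-2),2}\subset Z$, and Minkowski's inequality for the Duhamel term.
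\end{proof}

\subsection{Logarithmic coordinates}
For a symmetric function $f=f(|x'|,x'')$ set
$$
(T_\sigma f)(y,x''):=|\mathbb S^{k-1}|^{1/2}e^{(k/2-\sigma)y}f(e^y,x''),\qquad y\in\R,
$$
so that $\|T_\sigma f\|_{L^2(dy\,dx'')}=\||x'|^{-\sigma}f\|_2$. We write $D=-i\partial_y$. A hat denotes the Fourier transform in $y$, with dual variable $\mu$. We recall the Mellin diagonalization of the fractional Laplacian; the bounds on $\omega$ follow from Stirling's formula.

\begin{lemma}[Mellin representation, \cite{Herbst,Yafaev}]\label{L:Mellin}
For $f\in\cD$,
$$
\bigl\||\nabla'|^sf\bigr\|_2^2=\bigl\langle\omega(D)T_sf,T_sf\bigr\rangle,\qquad
\omega(\mu):=4^s\,\frac{|\Gamma(\frac k4+\frac{s+i\mu}2)|^2}{|\Gamma(\frac k4-\frac{s+i\mu}2)|^2}.
$$
Moreover, $\omega(\mu)\sim\jap\mu^{2s}$ and $|\omega'(\mu)|\lesssim\jap\mu^{2s-1}$.
\end{lemma}

\section{Local well-posedness}\label{S:local}

No symmetry is used in this section.

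\begin{lemma}[Trilinear estimate]\label{L:trilinear}
For $\sigma\geq0$,
$$
\bigl\|\bigl(|x|^{-\gamma}*(f_1\bar f_2)\bigr)f_3\bigr\|_{\dot H^\sigma_x}\lesssim\sum_{i=1}^3\|f_i\|_{\dot H^\sigma_x}\prod_{j\neq i}\|f_j\|_Z .
$$
\end{lemma}

\begin{proof}
Let $U=|x|^{-\gamma}*(f_1\bar f_2)$. As $|x|^{-\gamma}\in L^{d/\gamma,\infty}$, H\"older's inequality in Lorentz spaces gives $\|U\|_\infty\lesssim\|f_1\|_Z\|f_2\|_Z$. The Hardy--Littlewood--Sobolev inequality and the fractional Leibniz rule \cite{GO} give
$$
\bigl\||\nabla|^\sigma U\bigr\|_{\frac{2d}\gamma}\lesssim\bigl\||\nabla|^\sigma(f_1\bar f_2)\bigr\|_{\frac{2d}{2d-\gamma}}\lesssim\|f_1\|_{\dot H^\sigma_x}\|f_2\|_Z+\|f_1\|_Z\|f_2\|_{\dot H^\sigma_x}.
$$
A second application of the Leibniz rule bounds $\|Uf_3\|_{\dot H^\sigma_x}$ by a multiple of $\|U\|_\infty\|f_3\|_{\dot H^\sigma_x}+\||\nabla|^\sigma U\|_{2d/\gamma}\|f_3\|_Z$.
\end{proof}

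\begin{theorem}[Local well-posedness]\label{T:local}
Each $u_0\in\dot H^s_x$ generates a unique solution $u$ to \eqref{hartree} on a maximal open interval $I$, and $u$ is symmetric if $u_0$ is. If $S_I(u)<\infty$, then:
\begin{itemize}
\item (Scattering) $u$ is global and scatters.
\item (Regularity) If $u_0\in\dot H^\sigma_x$ with $\sigma\geq0$, then $u$ is bounded and scatters in $\dot H^\sigma_x$.
\item (Stability) All data sufficiently near $u_0$ in $\dot H^s_x$ generate global solutions of finite scattering size.
\end{itemize}
\end{theorem}

\begin{proof}
Let $J\ni0$ be an interval on which $\|e^{it\Delta}u_0\|_{L^2_tZ}\leq\eta$, and let $B\geq\|u_0\|_{\dot H^s_x}$. For $u,v$ with $L^\infty_t\dot H^s_x$ norms at most $2B$ and $L^2_tZ$ norms at most $2\eta$ on $J$, Lemma~\ref{L:trilinear} yields $\|F(u)\|_{L^1_t\dot H^s_x}\lesssim\eta^2B$ and
\begin{equation}\label{difference}
\|F(u)-F(v)\|_{L^1_t\dot H^s_x}\lesssim\eta(\eta+B)\|u-v\|_{L^\infty_t\dot H^s_x\cap L^2_tZ}.
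\end{equation}
By Lemma~\ref{L:Strichartz}, the Duhamel map is a contraction once $\eta$ is small depending on $B$. This gives existence and uniqueness, and uniqueness implies that symmetry is preserved. If $u_0\in\dot H^\sigma_x$ and $\eta$ is also small depending on $\sigma$, the Picard iterates stay bounded in $L^\infty_t\dot H^\sigma_x$. Thus $u$ is bounded in $\dot H^\sigma_x$ on compact subintervals of $I$.

Now suppose $S_I(u)<\infty$. Since $\|F(u)\|_{\dot H^\sigma_x}\lesssim\|u\|_Z^2\|u\|_{\dot H^\sigma_x}$, Gronwall's inequality shows that $u\in L^\infty_t\dot H^\sigma_x$ and $F(u)\in L^1_t\dot H^\sigma_x$ on all of $I$. Hence $e^{-it\Delta}u(t)$ converges in $\dot H^\sigma_x$ at both ends of $I$. Taking $\sigma=s$, we see that $u$ could be continued past a finite endpoint; so $I=\R$.

For stability, divide $\R$ into finitely many intervals on which $\|u\|_{L^2_tZ}\leq\eta$, with $\eta$ small depending on $\|u\|_{L^\infty_t\dot H^s_x}$. By \eqref{difference} and a continuity argument, a sufficiently small difference between $u$ and another solution grows by at most a fixed factor across each interval.
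\end{proof}

\section{Riesz potentials of symmetric densities}\label{S:potential}

Throughout this section, $\rho\geq0$ is symmetric, $[\rho]<\infty$, and $V=|x|^{-\gamma}*\rho$.

\begin{lemma}[Size of the potential]\label{L:size}
For $0\leq j\leq k-2-\gamma$,
\begin{equation}\label{Newton}
\int_{\R^d}|x'-a'|^{-\gamma-j}\rho(a)\,da\leq|x'|^{-j}[\rho].
\end{equation}
Consequently, $\|Vf\|_{\dot H^\sigma_x}\lesssim[\rho]\|f\|_{\dot H^\sigma_x}$ for $0\leq\sigma\leq m$.
\end{lemma}

\begin{proof}
The average of $|x'-a'|^{-\gamma-j}$ over rotations of $a'$ is a symmetric function of $|x'|$ and $|a'|$. As the kernel is superharmonic on $\R^k$, this average is at most $\max\{|x'|,|a'|\}^{-\gamma-j}$, which proves \eqref{Newton}. It follows that $|\nabla^jV(x)|\lesssim|x'|^{-j}[\rho]$ for integers $0\leq j\leq m$. The Leibniz rule and \eqref{Hardy} give the multiplier bound for $\sigma=0$ and $\sigma=m$, and interpolation gives the rest.
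\end{proof}

Define
$$
\kappa_j:=\gamma(\gamma+2)\cdots(\gamma+2j-2),\qquad j\geq1 .
$$

\begin{definition}[Regularly repulsive]\label{D:repulsive}
A function $\Phi:\R\to\R$ is \emph{regularly repulsive} if its force $w:=-\Phi'$ is non-negative, integrable, of class $C^{2n}$, and
\begin{equation}\label{force}
|w^{(j)}(y)|\leq\kappa_j\,w(y)\qquad\text{for all }y\in\R\text{ and }1\leq j\leq2n .
\end{equation}
\end{definition}

In this case $w$ and its first $2n$ derivatives are bounded and integrable, and
\begin{equation}\label{w hat}
|\hat w(\xi)|\lesssim\jap\xi^{-2n}\|w\|_1 .
\end{equation}

\begin{proposition}[Regularity of the force]\label{P:force}
For every $x''$, the function $y\mapsto V(e^y,x'')$ is regularly repulsive, and its force obeys $\|w\|_1\leq[\rho]$.
\end{proposition}

\begin{proof}
We begin with the potential of a sphere. Let $v(y)$ be the average of $|e^ye_1-\theta|^{-\gamma}$ over $\theta\in\mathbb S^{k-1}$. This function is $C^1$, tends to $1$ at $-\infty$, and obeys $|v|+|v'|\lesssim\min\{1,e^{-\gamma y}\}$. Let $\alpha=\frac{k-\gamma}2$, and let $C$ denote various positive constants. For $0<\re\zeta<\gamma$, the composition formula for Riesz kernels \cite[\S5.10]{LL} gives
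$$
\int_\R e^{\zeta y}v(y)\,dy=C\int_{\R^k}|x'|^{\zeta-k}|x'-e_1|^{-\gamma}\,dx'
=C\,\frac{\Gamma(\frac\zeta2)\,\Gamma(\frac{\gamma-\zeta}2)}{\Gamma(\alpha+\frac\zeta2)\,\Gamma(\alpha+\frac{\gamma-\zeta}2)} .
$$
Replacing $v$ by $-v'$ multiplies this by $\zeta$. With $N=2n$ and $\gamma_j=\gamma+2j-2$, the functional equation of the Gamma function yields
\begin{equation}\label{factor}
-\int_\R e^{\zeta y}v'(y)\,dy=C\,\frac{\Gamma(N+1+\frac\zeta2)}{\Gamma(\alpha+\frac\zeta2)}\cdot\frac{\Gamma(N+\frac{\gamma-\zeta}2)}{\Gamma(\alpha+\frac{\gamma-\zeta}2)}\cdot\prod_{j=1}^N\frac{\gamma_j+2j}{(2j+\zeta)(\gamma_j-\zeta)} .
\end{equation}

Each factor here is the two-sided Laplace transform of a non-negative integrable function. For the first two, this follows from $\alpha>N+1$, which is part of \eqref{conditions}, and the Beta integral
$$
\frac{\Gamma(p+\frac\zeta2)}{\Gamma(q+\frac\zeta2)}=\frac2{\Gamma(q-p)}\int_{-\infty}^0e^{\zeta y}e^{2py}(1-e^{2y})^{q-p-1}\,dy,\qquad q>p>0,
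$$
together with its reflection. The $j$th factor in the product is the transform of
$$
E_j(y):=\min\{e^{2jy},e^{-\gamma_jy}\}.
$$
Therefore $-v'=E_0*E_1*\cdots*E_N$ for some non-negative $E_0\in L^1$. For $j\geq1$ the function $E_j$ is Lipschitz, and $|E_j'|\leq\gamma_jE_j$ because $2j\leq\gamma_j$. Placing one derivative on each of $E_1,\dots,E_j$ proves \eqref{force} for $-v'$. Thus $v$ is regularly repulsive, and $\|v'\|_1=1$.

Next we observe that, for fixed $x''$, we have $V(\cdot,x'')=|\cdot|^{-\gamma}*\varrho$ on $\R^k$ for some radial measure $\varrho\geq0$. If $k=d$ there is nothing to prove. Otherwise we use, with $b=|x''-a''|$, the identity
$$
(b^2+|x'|^2)^{-\gamma/2}=C\int_{\R^k}|x'-z'|^{-\gamma}\,\frac{b^{k-\gamma}}{(b^2+|z'|^2)^{k-\gamma/2}}\,dz',
$$
which is the Euler--Lagrange equation of the Hardy--Littlewood--Sobolev optimizer \cite{Lieb}. Consequently,
$$
V(e^y,x'')=\int_{\R^k}v(y-\log|z'|)\,|z'|^{-\gamma}\,d\varrho(z').
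$$
This is a positive superposition of translates of $v$, with total weight $V(0,x'')\leq[\rho]$. The inequalities \eqref{force} are preserved by such superpositions.
\end{proof}

\section{A positive commutator}\label{S:comm}

In this section, $\Phi$ is regularly repulsive with force $w$, and $g\in C_c^\infty(\R)$. Define
\begin{gather*}
M(y,z):=\frac{\Phi(z)-\Phi(y)}{y-z}=\int_0^1w\bigl(\tau y+(1-\tau)z\bigr)\,d\tau,\\
W(\mu):=\frac1{2\pi}\iint e^{i\mu(y-z)}M(y,z)\,g(z)\overline{g(y)}\,dy\,dz .
\end{gather*}
The function $W$ is real. Integration by parts shows that it is $O(\jap\mu^{-2n})$, with a constant depending on $g$ and $\Phi$.

\begin{lemma}[Commutator identity]\label{L:identity}
Let $b\in C^1(\R)$ be real, with $|b'(\mu)|\lesssim\jap\mu^{2s-1}$. Then
\begin{equation}\label{identity}
2\im\bigl\langle b(D)(\Phi g),g\bigr\rangle=\int_\R b'(\mu)W(\mu)\,d\mu .
\end{equation}
Moreover,
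\begin{equation}\label{W bound}
\int_\R\jap\mu^{2s-1}|W(\mu)|\,d\mu\lesssim\|w\|_1\|g\|_{H^{s-1/2}}^2 .
\end{equation}
\end{lemma}

\begin{proof}
We have
$$
2\im\bigl(\widehat{\Phi g}\,\overline{\hat g}\bigr)(\mu)=\frac1{2\pi i}\iint e^{i\mu(y-z)}\bigl(\Phi(z)-\Phi(y)\bigr)g(z)\overline{g(y)}\,dy\,dz=-W'(\mu).
$$
Multiplying by $b$ and integrating by parts gives \eqref{identity}; there are no boundary terms since $n>s$. Fourier inversion for $w$ gives
$$
W(\mu)=\frac1{\sqrt{2\pi}}\int_0^1\int_\R\hat w(\xi)\,\hat g\bigl(\mu-(1-\tau)\xi\bigr)\,\overline{\hat g(\mu+\tau\xi)}\,d\xi\,d\tau .
$$
As $\jap\mu^{2s-1}\lesssim\jap\xi^{2s-1}\jap{\mu-(1-\tau)\xi}^{s-1/2}\jap{\mu+\tau\xi}^{s-1/2}$, the bound \eqref{W bound} follows from Cauchy--Schwarz in $\mu$ and \eqref{w hat}.
\end{proof}

The function $W$ need not be non-negative. The key point is that suitable averages of it are.

\begin{lemma}[An exact G\r{a}rding inequality]\label{L:Garding}
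For all $\mu_0\in\R$ and $\ell\geq L$,
$$
\int_\R\Bigl(1+\frac{(\mu-\mu_0)^2}{\ell^2}\Bigr)^{-n}W(\mu)\,d\mu\geq0 .
$$
\end{lemma}

\begin{proof}
Replacing $g$ by $e^{-i\mu_0y}g$, we may assume $\mu_0=0$. Let $G_{i,j}$ denote the convolution kernel of $(1+\partial/\ell)^{-i}(1-\partial/\ell)^{-j}$. Thus $G_{0,0}$ is the Dirac mass, and in general $G_{i,j}$ is the convolution of $i$ copies of $\ell e^{-\ell y}1_{y>0}$ with $j$ copies of its reflection. In particular, $G_{i,j}\geq0$ and
\begin{equation}\label{moment}
\ell^{-i-j}\int_\R e^{\gamma|y|/2}G_{i,j}(y)\,dy\leq\delta^{i+j},\qquad\text{where }\delta:=\frac1{\ell-\gamma/2}.
\end{equation}

The integral in the statement equals
$$
\mathcal I:=\iint G_{n,n}(y-z)M(y,z)\,g(z)\overline{g(y)}\,dy\,dz .
$$
Write $g=(1-\partial/\ell)^nq$, where $q$ is a Schwartz function. Integrating by parts, we transfer $(1+\partial_y/\ell)^n(1+\partial_z/\ell)^n$ onto $G_{n,n}(y-z)M(y,z)$. By the Leibniz rule,
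\begin{equation}\label{expansion}
\mathcal I=\sum_{i,j=0}^n\binom ni\binom nj\ell^{-i-j}\iint G_{i,j}(y-z)\,\partial_y^i\partial_z^jM(y,z)\,q(z)\overline{q(y)}\,dy\,dz .
\end{equation}
The term $i=j=0$ equals $P:=\int w|q|^2\,dy$. We will show that it dominates the sum of all the others.

Since $|w'|\leq\gamma w$, we may compare $w(\tau y+(1-\tau)z)$ with both $w(y)$ and $w(z)$. The geometric mean of the two bounds is
$$
w\bigl(\tau y+(1-\tau)z\bigr)\leq e^{\gamma|y-z|/2}\sqrt{w(y)w(z)} .
$$
Together with \eqref{force}, this gives
$$
|\partial_y^i\partial_z^jM(y,z)|\leq\kappa_{i+j}\,e^{\gamma|y-z|/2}\sqrt{w(y)w(z)}\int_0^1\tau^i(1-\tau)^j\,d\tau
$$
for $1\leq i+j\leq 2n$. We now use Young's inequality, \eqref{moment}, the bound $\binom ni\leq n^i/i!$, and the binomial series to obtain
\begin{align*}
|\mathcal I-P|&\leq P\sum_{r\geq1}\kappa_r(n\delta)^r\int_0^1\sum_{i+j=r}\frac{\tau^i(1-\tau)^j}{i!\,j!}\,d\tau\\
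&=P\sum_{r\geq1}\frac{\kappa_r(n\delta)^r}{r!}=P\bigl[(1-2n\delta)^{-\gamma/2}-1\bigr].
\end{align*}
By the choice of $L$ we have $2n\delta\leq\frac4{3\gamma+2}$, so the series converges and
$$
(1-2n\delta)^{-\gamma/2}\leq\Bigl(\frac{3\gamma+2}{3\gamma-2}\Bigr)^{\gamma/2}=\exp\Bigl(\gamma\artanh\frac2{3\gamma}\Bigr).
$$
The right-hand side is decreasing in $\gamma$ and equals $2$ at $\gamma=2$. Hence $|\mathcal I-P|\leq P$.
\end{proof}

We can now introduce our symbol:
\begin{equation}\label{beta0}
\beta_0(\mu):=\Bigl(\sqrt{(\mu+c)^2+L^2}-(\mu+c)\Bigr)^{2s}=L^{2s}\exp\Bigl(-2s\arsinh\frac{\mu+c}L\Bigr).
\end{equation}
It is positive and decreasing, it obeys $|\beta_0'(\mu)|\lesssim\jap\mu^{2s-1}$, and $\beta_0(\mu)\sim\jap\mu^{2s}$ for $\mu\leq0$.

\begin{proposition}[Sign of the commutator]\label{P:sign}
We have $\im\langle\beta_0(D)(\Phi g),g\rangle\leq0$.
\end{proposition}

\begin{proof}
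By Lemma~\ref{L:identity}, it suffices to write $-\beta_0'$ as a positive superposition of the weights appearing in Lemma~\ref{L:Garding}; the use of Fubini's theorem is justified by \eqref{W bound}.

Put $\xi=\mu+c$ and $R=\sqrt{\xi^2+L^2}$, so that $-\beta_0'(\mu)=2s(R-\xi)^{2s}/R$. We claim that
\begin{equation}\label{superposition}
-\beta_0'(\mu)=C\int_0^\infty\frac{t^{2s-1}\,dt}{\bigl((\xi+t)^2+L^2\bigr)^{2s+1/2}}
\end{equation}
for some $C>0$. Indeed, if $t=Re^\theta$, then
$$
(\xi+t)^2+L^2=2t\bigl(R+\xi+2R\sinh^2\tfrac\theta2\bigr).
$$
After symmetrizing in $\theta$, the integral in \eqref{superposition} becomes a constant multiple of
$$
R^{-1/2}\int_\R\frac{\cosh\frac\theta2\,d\theta}{\bigl(R+\xi+2R\sinh^2\frac\theta2\bigr)^{2s+1/2}}=\frac{C'}{R\,(R+\xi)^{2s}}=\frac{C'(R-\xi)^{2s}}{L^{4s}R},
$$
as one sees by taking $\sinh\frac\theta2$ as the variable of integration. This proves \eqref{superposition}.

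If $p:=2s+\frac12$ equals $n$, we are done. Otherwise $p<n$, and we insert into \eqref{superposition} the formula
$$
X^{-p}=C''\int_0^\infty(X+\lambda)^{-n}\lambda^{n-p-1}\,d\lambda,\qquad X=(\xi+t)^2+L^2 .
$$
The weights that arise have $\mu_0=-c-t$ and $\ell=\sqrt{L^2+\lambda}\geq L$.
\end{proof}

\section{The monotonicity formula}\label{S:mono}

It remains to treat the Laplacian. This is where the first condition in \eqref{conditions} enters. Note that $\beta_0$ extends analytically to the strip $|\im\mu|<L$, with polynomial growth.

\begin{lemma}[The kinetic symbol]\label{L:kinetic}
There exists $\eps_0>0$ such that $\beta:=\beta_0+\eps_0$ satisfies
$$
-\im\Bigl[\beta(\mu+i)\bigl(\nu^2+(\mu-is)^2\bigr)\Bigr]\gtrsim1\qquad\text{for all }\mu\in\R .
$$
\end{lemma}

\begin{proof}
Write $\mu+c+i=L\sinh(\phi+i\psi)$ with $\phi\in\R$ and $0<\psi<\frac\pi2$; that is,
$$
L\sinh\phi\cos\psi=\mu+c\qquad\text{and}\qquad L\cosh\phi\sin\psi=1 .
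$$
Then $\cot^2\psi=L^2\cosh^2\phi\cos^2\psi=(\mu+c)^2+L^2\cos^2\psi$. As $L^2+1=4c^2$, we obtain
$$
\psi\geq\sin\psi\geq1/\Lambda,\qquad\text{where }\Lambda:=\sqrt{(\mu+c)^2+4c^2}.
$$

By \eqref{beta0}, the argument of $\beta_0(\mu+i)$ is $-2s\psi$. On the strip $|\im\mu|\leq1$, the logarithmic derivative of $\beta_0$ has modulus at most $2s/\sqrt{L^2-1}<1$. Hence $2s\psi<1$ and $\re\beta_0(\mu+i)\sim\beta_0(\mu)$. It follows that
\begin{align*}
-\im\Bigl[\beta_0(\mu+i)\bigl(\nu^2+(\mu-is)^2\bigr)\Bigr]
&=\re\beta_0(\mu+i)\Bigl[(\mu^2+\nu^2-s^2)\tan(2s\psi)+2s\mu\Bigr]\\
&\geq2s\,\re\beta_0(\mu+i)\,K(\mu),
\end{align*}
where
$$
K(\mu):=\frac{\mu^2+\nu^2-s^2}\Lambda+\mu .
$$

Clearly $K(\mu)>0$ for $\mu\geq0$. For $\mu=-t\leq0$, we use the identity
$$
(t^2+c^2)^2-t^2\Lambda^2=c\,(t-c)^2(2t+c)\geq0
$$
to see that $K(\mu)\geq(\nu^2-s^2-c^2)/\Lambda$, which is positive by \eqref{conditions}. Furthermore, $K(\mu)\to c$ as $\mu\to-\infty$ and $K(\mu)\to\infty$ as $\mu\to\infty$. Thus $K\gtrsim1$.

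The quantity in the lemma is therefore at least $c_1\beta_0(\mu)+2s\eps_0\mu$, for some $c_1>0$ independent of $\eps_0$. For $\mu\leq0$ we have $\beta_0(\mu)\sim\jap\mu^{2s}\geq\jap\mu$, so the second term is absorbed by the first if $\eps_0$ is small. For $\mu\geq0$ the sum is positive and tends to infinity.
\end{proof}

With $\beta$ as in Lemma~\ref{L:kinetic}, we define
\begin{equation}\label{Q def}
Q(f_1,f_2):=\bigl\langle\beta(D)T_sf_1,T_sf_2\bigr\rangle_{L^2(dy\,dx'')}\qquad\text{and}\qquad Q(f):=Q(f,f).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:mono}]
As $\eps_0\leq\beta(\mu)\lesssim\jap\mu^{2s}$, Lemma~\ref{L:Mellin} shows that $Q$ is a bounded Hermitian form on the symmetric functions in $\dot H^s_x$ and that \eqref{Q bounds} holds. We claim that for all symmetric $f\in H^m_x$, and all $V$ as in Section~\ref{S:potential},
\begin{equation}\label{two signs}
\im Q(Vf,f)\leq0\qquad\text{and}\qquad2\im Q(-\Delta f,f)\leq-c_0\bigl\||x'|^{-s-1}f\bigr\|_2^2 .
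\end{equation}
By Lemma~\ref{L:size} and \eqref{Hardy}, every term here is continuous on $H^m_x$. We may therefore assume $f\in\cD$.

To prove the first inequality, fix $x''$. By Proposition~\ref{P:force}, we may apply Proposition~\ref{P:sign} with $\Phi(y)=V(e^y,x'')$ and $g=T_sf(\cdot,x'')$. The constant $\eps_0$ contributes nothing, because $V$ is real. Now integrate in $x''$.

For the second inequality, note that $Q(-\Delta''f,f)$ is real. Let $h=T_{s+1}f$. On symmetric functions, $\Delta'=e^{-2y}(\partial_y^2+2\nu\partial_y)$, from which we find
$$
T_sf=e^yh\qquad\text{and}\qquad T_s(-\Delta'f)=e^{-y}\bigl(\nu^2+(D-is)^2\bigr)h .
$$
Since $\hat h$ is entire and decays rapidly in horizontal strips, a shift of contour justifies the rule $e^y\beta(D)e^{-y}=\beta(D+i)$. Therefore
$$
Q(-\Delta'f,f)=\iint\beta(\mu+i)\bigl(\nu^2+(\mu-is)^2\bigr)|\hat h(\mu,x'')|^2\,d\mu\,dx'',
$$
and Lemma~\ref{L:kinetic} completes the proof of \eqref{two signs}.

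By Lemma~\ref{L:size}, multiplication by $V(t)$ is locally integrable in time with values in the bounded operators on $\dot H^\sigma_x$, for $0\leq\sigma\leq m$. So the linear equation \eqref{linear} is well-posed in each of these spaces, and it preserves symmetry. If $u(t_1)\in H^m_x$, then $u\in C_tH^m_x$. As $m\geq s+2$, the solution is then locally absolutely continuous with values in $\dot H^s_x$, and
$$
\frac d{dt}Q(u)=2\im Q(-\Delta u+Vu,u)\leq-c_0\int_{\R^d}\frac{|u|^2}{|x'|^{2s+2}}\,dx
$$
for almost every $t$. Since $2s+2=\gamma$, this yields \eqref{mono}. The general case follows by approximating $u(t_1)$ in $\dot H^s_x$, keeping $V$ fixed, and using Fatou's lemma.
\end{proof}

\begin{remark}\label{R:Fresnel}
Theorem~\ref{T:mono} fails if one assumes only that $V$ is smooth and radially non-increasing. On a large ball, any radial phase can be made non-increasing by inserting thin downward steps of height $2\pi$. A short, strong pulse of such a potential acts approximately as multiplication by $e^{-i\lambda|x|^2}$, with $\lambda$ as large as we please. The free flow then focuses a fixed Schwartz datum to scale $\lambda^{-1}$, so $\||x|^{-s}u(t)\|_2$ admits no bound in terms of the data.
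\end{remark}

\section{Global well-posedness and scattering}\label{S:global}

The form $Q$ controls only the incoming part of the critical norm. Gronwall's inequality would recover the whole norm at the price of an exponential. The next lemma gives a polynomial bound instead. We use the equivalent Hilbert norm
$$
\|f\|_X^2:=\bigl\||\nabla'|^sf\bigr\|_2^2+\bigl\||\nabla''|^sf\bigr\|_2^2
$$
on $\dot H^s_x$, and we write $\|f\|_Y:=\||x'|^{-s}f\|_2$.

\begin{lemma}[Growth of the critical norm]\label{L:growth}
For $V$ as in Section~\ref{S:potential} and symmetric $f\in\dot H^s_x$,
$$
\bigl|\im\langle Vf,f\rangle_X\bigr|\lesssim[\rho]\,\|f\|_X^{2-\frac1s}\|f\|_Y^{\frac1s}.
$$
\end{lemma}

\begin{proof}
By density, we may take $f\in\cD$. For the derivatives in $x'$, we use Lemma~\ref{L:Mellin}, then Lemma~\ref{L:identity} with $b=\omega$, and Proposition~\ref{P:force}. Their contribution is at most a multiple of
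$$
[\rho]\,\bigl\|\jap D^{s-\frac12}T_sf\bigr\|_2^2\leq[\rho]\,\bigl\|\jap D^sT_sf\bigr\|_2^{2-\frac1s}\|T_sf\|_2^{\frac1s},
$$
which is acceptable. This completes the proof when $k=d$.

Now let $k<d$ and let $\mathcal F$ denote the Fourier transform in $x''$. The function $(b^2+|x''|^2)^{-\gamma/2}$ is a constant multiple of $\int_0^\infty e^{-\tau(b^2+|x''|^2)}\tau^{\gamma/2-1}\,d\tau$. Its Fourier transform is thus positive, with $j$th absolute moment equal to $C_jb^{-\gamma-j}$. Taking $b=|x'-a'|$ and using \eqref{Newton}, we get
$$
\int|\eta|^j\,|\mathcal FV(x',\eta)|\,d\eta\lesssim|x'|^{-j}[\rho]\qquad\text{for }j\in\{1,2s\}.
$$
As $V$ is real, $\im\langle|\nabla''|^{2s}(Vf),f\rangle$ involves only the commutator of $|\nabla''|^{2s}$ with $V$. In view of the elementary bound
$$
\bigl||\eta_1|^{2s}-|\eta_2|^{2s}\bigr|\lesssim|\eta_1-\eta_2|\,\bigl(|\eta_1||\eta_2|\bigr)^{s-\frac12}+|\eta_1-\eta_2|^{2s}
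$$
and Young's inequality, this term is at most a multiple of
$$
[\rho]\iint\Bigl(\frac{|\eta|^{2s-1}}{|x'|}+\frac1{|x'|^{2s}}\Bigr)|\mathcal Ff(x',\eta)|^2\,d\eta\,dx' .
$$
H\"older's inequality and \eqref{Hardy} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main} and Corollary~\ref{C:main}]
Let $u:I\times\R^d\to\C$ be the maximal solution given by Theorem~\ref{T:local}. It is symmetric. Put $\rho=|u|^2$ and $V=|x|^{-\gamma}*\rho$.

We first check that $[\rho(t)]$ is locally integrable. Theorem~\ref{T:mono} with zero potential shows that $\||x'|^{-\gamma/2}e^{it\Delta}f\|_{L^2_{t,x}}\lesssim\|f\|_{\dot H^s_x}$ for symmetric $f$. By Lemma~\ref{L:trilinear}, $F(u)\in L^1_t\dot H^s_x$ on compact subintervals of $I$. The assertion now follows from the Duhamel formula and Minkowski's inequality.

We may therefore apply Theorem~\ref{T:mono} to $u(t)$ and to its time reversal $\overline{u(-t)}$, in both cases starting from $t_1=0$. This gives
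\begin{equation}\label{a priori}
\sup_{t\in I}\|u(t)\|_Y^2+\int_I[\rho(t)]\,dt\lesssim A^2 .
\end{equation}

The free flow is unitary on $X$, and $e^{-it\Delta}u(t)$ is locally absolutely continuous with values in $X$. By Lemma~\ref{L:growth} and \eqref{a priori},
$$
\Bigl|\frac d{dt}\|u(t)\|_X^2\Bigr|=2\bigl|\im\langle Vu,u\rangle_X\bigr|\lesssim[\rho(t)]\,A^{\frac1s}\|u(t)\|_X^{2-\frac1s}.
$$
Integrating and using \eqref{a priori} again, we find $\|u(t)\|_X^{1/s}\lesssim A^{1/s}(1+A^2)$. As $2s=\gamma-2$, this says that
$$
\sup_{t\in I}\|u(t)\|_{\dot H^s_x}\lesssim A(1+A)^{\gamma-2}.
$$
Finally, Lemmas~\ref{L:Strichartz} and~\ref{L:size} yield
$$
S_I(u)\lesssim A+\int_I[\rho(t)]\,\|u(t)\|_{\dot H^s_x}\,dt\lesssim A(1+A)^\gamma .
$$
By Theorem~\ref{T:local}, the solution is global and scatters, and the conclusions of Corollary~\ref{C:main} hold. With $I=\R$, the estimates above are \eqref{main 1} and \eqref{main 2}.
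\end{proof}

\end{document}
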